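# Wild spheres in codimension two that cannot be approximated by tame ones

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$ we construct a topological embedding $S^n\to\mathbb R^{n+2}$, smooth except at one point, that is not a uniform limit of PL embeddings or of locally flat embeddings. Moreover, for every closed orientable $n$-manifold $M$ with $n\ge 3$, the tame embeddings are nowhere dense among the embeddings $M\to\mathbb R^{n+2}$. The obstruction is a rigid form of Melikhov's rationality obstruction for wild knots.

## 1. Introduction

Can every topological embedding of one manifold in another be approximated by PL embeddings, or by locally flat ones? The best previously known results are the following; see [DV] for background.

* In codimension at least three, PL approximation is always possible (Chernavskii for cells and spheres, Miller [Mil] for PL manifolds).
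* In codimension one, locally flat approximation is always possible (Bing [Bi], Ancel–Cannon [AC], Ancel [An]).
* In codimension two, Venema proved that embeddings of cells [V2], and of connected surfaces with nonempty boundary [V1], have locally flat PL approximations.
* Giffen, Eaton–Pixley–Venema and Matsumoto found codimension two embeddings with no PL approximation (see [Ma] and [HP, §1]). These examples are even-dimensional, and the embedded manifolds are not simply connected.
* As Hayden and Piccirillo recount [HP, §1], the PL problem then long remained open for simply connected manifolds, and for all manifolds in odd dimensions. They settled ambient dimension four: every smooth 4-manifold contains a locally flat 2-sphere with no PL approximation. Examples in certain 4-manifolds also follow from [LL] and [KR]. These arguments use invariants special to smooth 4-manifolds.

To my knowledge, both cases have remained open in ambient dimensions at least five. This includes the basic case of spheres in Euclidean space. We settle them here.

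Call an embedding $g$ of a closed manifold $M$ **tame** if every point of $g(M)$ lies in a chart of the ambient manifold in which $g(M)$ is a subpolyhedron. PL embeddings with arbitrary singularities are tame. So are smooth embeddings and topologically locally flat embeddings.

**Theorem A.** *For every $n\ge3$ there are a topological embedding $f:S^n\to\mathbb R^{n+2}$, which is a smooth embedding off one point, and an open neighborhood $U$ of $f(S^n)$ such that no tame embedding $g:S^n\to U$ satisfies $g_*[S^n]=f_*[S^n]$ in $H_n(U)$. In particular, $f$ is not a uniform limit of tame embeddings.*

Combining this with [HP] for $n=2$ and the classical case $n=1$ gives a complete answer for spheres.

**Corollary.** *Let $n\geq 1$. Every embedding $S^n\to\mathbb R^{n+2}$ can be approximated by PL embeddings if and only if $n=1$.*

The failure of approximation is in fact generic. Let $M$ be a closed connected oriented $n$-manifold and $N$ an oriented PL $(n+2)$-manifold without boundary. The *normal Euler class* of an embedding $e:M\to N$ is $e^*u\in H^2(M)$, where $u\in H^2(N)$ is Poincaré dual to $e_*[M]$. Let $\operatorname{Emb}_0(M,N)$ be the space of topological embeddings with zero normal Euler class, with the compact-open topology. It consists of all embeddings if $H^2(N)=0$ or $H^2(M)=0$.

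**Theorem B.** *For all such $M$ and $N$ with $n\ge3$, the tame embeddings are nowhere dense in $\operatorname{Emb}_0(M,N)$.*

### The idea

Melikhov [Me1, Me2] pairs a wild knot in $S^3$ with an auxiliary knot. He studies power series attached to the pair, among them Cochran's series, which records repeated division by $t-1$ in the infinite cyclic cover. The series are rational for tame knots and can be irrational for wild ones. This obstructs isotopy. It does not by itself obstruct approximation, because an approximation need only match finitely many coefficients.

We replace the auxiliary knot by a 2-complex, whose relations hold *exactly* in the complement of every close approximation. Throughout, $P$ is the presentation complex of
$$\langle\, \mu,a,b \mid \mu a\mu^{-1}=a^3,\quad \mu b\mu^{-1}=b^4,\quad [a,b]=1\,\rangle ,$$
and $\mu$ will be a meridian.

In the infinite cyclic cover, $a$ and $b$ span a torus $T$. A cup product $\varphi$ detects $T$, and $t$ multiplies $\varphi$ by $3\cdot4=12$. Our complement has $H_2=0$, so $T=(t-1)^jT_j$ for every $j$, and $\varphi(T_j)=11^{-j}$. This sequence satisfies no monic linear recurrence over $\mathbb Z[1/6]$, whereas finite generation would force one. Section 2 turns this observation into an obstruction that applies to all tame embeddings. The cup product lives at the level of the quotient $G/[G',G'']$, which also plays a central role in [Me2].

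Sections 3 and 4 realize the configuration with a wild sphere. They use a locally finite version of Kervaire's construction of knots with prescribed group [Ke].

**Conventions.** We fix $n\ge3$ and put $m=n+2$. Homology has integer coefficients unless indicated. For an abelian group $A$, let $d(A)$ be its minimal number of generators. This number does not increase on passing to subgroups or quotients. We put $\Lambda=\mathbb Z[t^{\pm1}]$.

## 2. The obstruction

**Proposition 2.1.** *Let $E$ be a connected manifold with finitely generated fundamental group, and let $\theta:H_1(E)\to\mathbb Z$ be a homomorphism. Let $p_1,\dots,p_k:P\to E$ be maps, and write $\mu_i,a_i,b_i$ for the images of $\mu,a,b$ under $p_i$. Suppose that*

1. *$\theta(\mu_i)=1$ for all $i$;*
2. *$a_1,\dots,a_k$ are linearly independent in $H_1(E;\mathbb Z/2)$;*
3. *$b_1,\dots,b_k$ are linearly independent in $H_1(E;\mathbb Z/3)$.*

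*Then $k\le 3\,d(H_2(E))$.*

*Proof.* We may assume that $k\geq1$, that $d=d(H_2(E))$ is finite, and that the $p_i$ are based maps. The relations of $P$ give $\theta(a_i)=\theta(b_i)=0$.

Let $\tilde E$ be the infinite cyclic cover defined by $\theta$, and let $A=H_1(\tilde E)$. Choose the generator $t$ of the deck group so that it acts on $A$ as conjugation by any element with $\theta=1$. Since $\pi_1(E)$ is finitely generated, $A$ is a finitely generated $\Lambda$-module. The loops $a_i,b_i$ define elements of $A$ with
$$ta_i=3a_i,\qquad tb_i=4b_i .$$
Milnor's exact sequence [Mi]
$$H_2(\tilde E)\xrightarrow{t-1}H_2(\tilde E)\to H_2(E)\to A\xrightarrow{t-1}A$$
gives
$$d\big(\ker(t-1:A\to A)\big)\le d,\qquad d\big(H_2(\tilde E)/(t-1)H_2(\tilde E)\big)\le d. \tag{1}$$

*Step 1: most of the $a_i$ and $b_i$ are rationally independent.* Let $S\subset A$ be the submodule generated by the $a_i$. It is a finitely generated module over the principal ideal domain $\Lambda/(t-3)=\mathbb Z[1/3]$. By hypothesis 2,
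$$k\le\dim_{\mathbb Z/2} S/2S=\operatorname{rank}S+\dim_{\mathbb Z/2}\{s\in S:2s=0\}.$$
Since $t-1$ acts on $S$ as $2$, the last term is at most $d$ by (1). Hence $\operatorname{rank}S\ge k-d$.

The same argument applies to the $b_i$, using the ring $\Lambda/(t-4)=\mathbb Z[1/2]$ and the prime $3$. So there is an index set $I$ with $|I|\ge k-2d$ such that each of the families $(a_i)_{i\in I}$ and $(b_i)_{i\in I}$ is linearly independent in $A\otimes\mathbb Q$.

*Step 2: detecting the tori.* By the structure theorem over $\mathbb Q[t^{\pm1}]$, we can write
$$A\otimes\mathbb Q=A_3\oplus A_4\oplus A',$$
where $A_c$ is the $(t-c)$-primary torsion submodule. Let $\rho_c:A\to A_c$ be the resulting $\Lambda$-linear projections. In $A\otimes\mathbb Q$ we have $a_i\in A_3$ and $b_i\in A_4$.

The diagonal of $\tilde E$ and the integral Künneth formula give a natural map $H_2(\tilde E)\to A\otimes_{\mathbb Z}A$. Compose it with $\rho_3\otimes\rho_4$ to obtain
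$$\varphi:H_2(\tilde E)\to A_3\otimes_{\mathbb Q}A_4 .$$
This map is $\Lambda$-linear when $t$ acts diagonally on the target.

The relation $[a,b]=1$ gives a map of a torus to $\tilde E$, spanned by $a_i$ and $b_i$. Its fundamental class $T_i$ has image $\pm(a_i\otimes b_i-b_i\otimes a_i)$ in $A\otimes A$. Therefore $\varphi(T_i)=\pm\, a_i\otimes b_i$. For $i\in I$ these elements are linearly independent, and they are killed by $t-12$.

*Step 3: finite generation.* Let $D=\mathbb Z[1/6]$. For $c=3,4$, the $D$-span of $\rho_c(A)$ is a finitely generated module over $D[t^{\pm1}]/((t-c)^r)$ for some $r$. This ring is finitely generated as a $D$-module, because $c$ is a unit of $D$.

Since $\varphi$ factors through $A\otimes A$, the $D$-span $J$ of its image is therefore a finitely generated $D$-module. It is also $t$-invariant. By Step 2, the kernel of $t-12$ on $J$ has rank at least $|I|$, and hence so does the cokernel. Thus
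$$\bar J=J/(11,\,t-12)J=J/(11,\,t-1)J$$
has dimension at least $|I|$ over $\mathbb Z/11$.

Because $D/11D=\mathbb Z/11$, the map $\varphi$ induces a surjection $H_2(\tilde E)/(t-1)H_2(\tilde E)\to\bar J$. Now (1) gives $k-2d\le|I|\le d$. ∎

The obstruction uses tameness only through the next lemma.

**Lemma 2.2.** *Let $Q$ be a compact connected $m$-manifold, and let $X\subset\operatorname{int}Q$ be the image of a tame embedding of a closed $n$-manifold. Then $Q\setminus X$ is connected and has finitely generated fundamental group.*

*Proof.* Since $X$ is closed and has codimension two, it separates no connected open subset of $Q$. Every point of $Q$ has a connected open neighborhood $O$ with $\pi_1(O\setminus X)$ finitely generated. At a point of $X$, take an open star in a polyhedral chart. Then $O\setminus X$ is homotopy equivalent to the complement of a subpolyhedron in a sphere.

Choose a finite cover of $Q$ by connected open sets $B_j$, so small that whenever $B_j$ meets $B_l$, both lie in one such neighborhood $O_{jl}$. Pick $x_j\in B_j\setminus X$.

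Subdivide a loop in $Q\setminus X$ into arcs, each contained in some $B_j$, and join a point of each arc to $x_j$ within $B_j\setminus X$. This expresses any loop based at $x_1$, up to homotopy, as a product of paths from $x_j$ to $x_l$ in $O_{jl}\setminus X$. For each of the finitely many pairs $(j,l)$, all such paths are generated, up to homotopy, by one path and finitely many loops. ∎

**Corollary 2.3.** *Let $Q$ be a compact connected oriented $m$-manifold and $M$ a closed connected oriented $n$-manifold. Let $h:M\to\operatorname{int}Q$ be an embedding with $h_*[M]=0$ in $H_n(Q,\partial Q)$. Let $p_1,\dots,p_k:P\to\operatorname{int}Q\setminus h(M)$ be maps such that*

* *each $p_i(\mu)$ bounds a singular disk in $\operatorname{int}Q$ having intersection number $1$ with $h_*[M]$;*
* *the $p_i(a)$ are independent in $H_1(Q;\mathbb Z/2)$, and the $p_i(b)$ are independent in $H_1(Q;\mathbb Z/3)$;*
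* *$k>3\big(d(H_2(Q))+d(H_1(M))\big)$.*

*Put $U=\operatorname{int}Q\setminus\bigcup_i p_i(P)$. Then no tame embedding $g:M\to U$ satisfies $g_*[M]=h_*[M]$ in $H_n(U)$.*

*Proof.* Suppose that $g$ exists, and let $E=\operatorname{int}Q\setminus g(M)$. By Lemma 2.2, $E$ is connected and $\pi_1(E)$ is finitely generated. Duality gives
$$H_3(\operatorname{int}Q,E)\cong H^{n-1}(M)\cong H_1(M).$$
The exact sequence of the pair then gives $d(H_2(E))\le d(H_2(Q))+d(H_1(M))$.

Since $g_*[M]=0$ in $H_n(Q,\partial Q)$, the cycle $g(M)$ bounds modulo $\partial Q$. Intersection with a bounding chain defines a linking homomorphism $\theta:H_1(E)\to\mathbb Z$. With the appropriate sign, its value on the boundary of a singular disk $\Delta$ is the intersection number of $\Delta$ with $g(M)$. That number depends only on the homology class of $g(M)$ in the complement of $\partial\Delta$. Hence $\theta(p_i(\mu))=1$.

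The independence hypotheses hold in $E$ because they hold in $Q$. This contradicts Proposition 2.1. ∎

## 3. An infinite presentation

Take generators $\mu$ and $a_j,b_j$ for $j\ge0$, and relators
$$\alpha_j=a_j^3\,\mu a_j^{-1}\mu^{-1},\qquad \beta_j=b_j^4\,\mu b_j^{-1}\mu^{-1},\qquad \tau_j=[a_j,b_j],$$
$$\gamma_j=a_{j+1}^{11}a_j^{-2},\qquad \delta_j=b_{j+1}b_j^{-3}.$$
Call $j$ the *level* of $a_j$ and $b_j$. For $0\le i\le j\le\infty$ with $i$ finite, let $K[i,j]$ be the presentation complex on $\mu$, the generators with levels in $[i,j]$, and the relators involving only these generators. Thus $K[0,0]=P$. We denote 2-cells by the names of their relators.

**Lemma 3.1.** *The quotient of $\pi_1K[i,\infty]$ by the normal closure of $\mu$ is $\mathbb Z/2\oplus\mathbb Z/3$, with summands generated by $a_i$ and $b_i$. In this quotient, $a_j=b_j=1$ for all $j>i$.*

*Proof.* When $\mu=1$, the relators $\alpha_j,\beta_j$ say that $a_j^2=b_j^3=1$. The relators $\gamma_j,\delta_j$ then say that $a_{j+1}=b_{j+1}=1$. What remains is $a_i^2=b_i^3=[a_i,b_i]=1$. ∎

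A cellular 2-cycle is *spherical* if it is represented by a map from $S^2$. We use the following form of Hopf's formula.

> **(H)** Let $F$ be the free group of a presentation and $R$ the normal closure of its relators. If $\prod_r r^{c_r}=1$ in $F/[F,R]$, then the chain $\sum_r c_r r$ is a spherical cycle of the presentation complex.

Indeed, an element of $[F,R]$ is a product of conjugates of relators and their inverses in which each relator has total exponent zero. So the hypothesis gives such a product that equals $1$ in $F$ and in which $r$ has total exponent $c_r$. This identity defines the required map from $S^2$.

**Lemma 3.2.** *The following three chains are spherical cycles in $K[j,j+1]$:*
$$x_j=11\alpha_{j+1}-2\alpha_j-2\gamma_j,\qquad y_j=\beta_{j+1}-3\beta_j-3\delta_j,\qquad \tau_j .$$

*Proof.* Work in the group $F/[F,R]$ of this finite presentation, where all relators are central. Omit the index $j$, and use a prime for the index $j+1$. We have
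$$\mu a\mu^{-1}=\alpha^{-1}a^3,\qquad \mu b\mu^{-1}=\beta^{-1}b^4,\qquad a'^{\,11}=\gamma a^2,\qquad b'=\delta b^3,$$
together with the primed versions of the first two equations.

Conjugating the third equation by $\mu$ gives $\alpha'^{-11}a'^{\,33}=\gamma\alpha^{-2}a^6$. Cubing it gives $a'^{\,33}=\gamma^3a^6$. Hence $\alpha'^{\,11}=\alpha^2\gamma^2$.

Conjugating the fourth equation by $\mu$ gives $\beta'^{-1}b'^{\,4}=\delta\beta^{-3}b^{12}$. Its fourth power is $b'^{\,4}=\delta^4b^{12}$. Hence $\beta'=\beta^3\delta^3$.

Since $\tau=[a,b]$ is central, $[a^r,b^s]=\tau^{rs}$ for all $r,s$. Conjugation by $\mu$ gives $\tau=[a^3,b^4]=\tau^{12}$. So $\tau^{11}=1$, and likewise $\tau'^{\,11}=1$. Finally,
$$\tau^6=[a^2,b^3]=[a'^{\,11},b']=\tau'^{\,11}=1 .$$
Thus $\tau=1$. Now apply (H). ∎

Let $C_1$ be the free abelian group on all the $a_j,b_j$, and let $C_2$ be the free abelian group on all the relators. Let $\partial:C_2\to C_1$ record exponent sums. Put
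$$u_j=\gamma_j+\alpha_j-5\alpha_{j+1},\qquad v_j=\delta_j+\beta_j .$$

**Lemma 3.3.** *The elements $\alpha_0,\beta_0$ and $u_j,v_j,x_j,y_j,\tau_j$ $(j\ge0)$ form a basis of $C_2$. The change of basis matrix and its inverse have finitely many nonzero entries in each row and each column. Moreover,*
$$\partial\alpha_0=2a_0,\quad \partial\beta_0=3b_0,\quad \partial u_j=a_{j+1},\quad \partial v_j=b_{j+1},\quad \partial x_j=\partial y_j=\partial\tau_j=0 .$$

*Proof.* The boundary formulas are immediate. The inverse change of basis is given by
$$\alpha_{j+1}=x_j+2u_j,\qquad \beta_{j+1}=y_j+3v_j,\qquad \gamma_j=u_j-\alpha_j+5\alpha_{j+1},\qquad \delta_j=v_j-\beta_j ,$$
where the first two formulas are substituted into the last two. In both directions, indices change by at most one. ∎

## 4. The wild sphere

An open manifold is *simply connected at infinity* if every compact set $C$ lies in a compact set $C'$ with connected complement such that loops outside $C'$ contract outside $C$. We use the following theorem of Stallings [St] and Siebenmann [Si].

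> A contractible open manifold of dimension $m\ge5$ that is simply connected at infinity is homeomorphic to $\mathbb R^m$. If it is smooth, it is diffeomorphic to $\mathbb R^m$.

Approximability depends only on a neighborhood of the embedded sphere. So we may compute the obstruction in a different ambient manifold containing the same neighborhood.

**Proposition 4.1.** *There are a closed connected oriented topological $m$-manifold $W$, an oriented topologically embedded $n$-sphere $\Sigma\subset W$, and a map $p:P\to W\setminus\Sigma$ with the following properties.*

1. *$H_1(W)=\mathbb Z/2\oplus\mathbb Z/3$, with summands generated by $p(a)$ and $p(b)$, and $H_2(W)=0$.*
2. *$[\Sigma]=0$ in $H_n(W)$. The loop $p(\mu)$ bounds a singular disk that meets $\Sigma$ exactly once, transversely and positively, at a locally flat point.*
3. *Some open neighborhood $\Omega$ of $\Sigma$ in $W$ embeds as an open subset of $S^m$. The resulting embedding $S^n\cong\Sigma\to S^m$ is a smooth embedding off one point.*

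*Proof.* **Step 1: a locally finite handlebody.** Start with the half-space $V_0=\mathbb R^m\times[0,\infty)$, its boundary $Y_0=\mathbb R^m$, and the plane $L=\mathbb R^n\times0\subset Y_0$. For $q=1,2,3$ we attach a locally finite family of smooth $q$-handles to $V_{q-1}$, obtaining $V_q$ with boundary $Y_q$. All attaching tubes will miss $L$, so $L$ is a properly embedded smooth submanifold of each $Y_q$.

We identify $Y_{q-1}$ minus the attaching spheres with $Y_q$ minus the belt spheres, by the standard diffeomorphism that is the identity outside the tubes.

To keep track of the end, put
$$Y_0[i,j]=\{x\in\mathbb R^m: i<|x|<j+1\}.$$
Each $q$-handle will have an interval of levels, either $[l,l]$ or $[l,l+1]$. Its tube will lie in $Y_{q-1}[l,l]$ or $Y_{q-1}[l,l+1]$ respectively. Only finitely many handles will have a given interval, which ensures local finiteness.

Define $Y_q[i,j]$ from $Y_{q-1}[i,j]$ by deleting all attaching spheres of $q$-handles and adding the belt spheres of those $q$-handles whose levels lie in $[i,j]$. This is an open subset of $Y_q$. We will repeatedly use that deleting a closed subset which is a submanifold of codimension at least three changes neither connectedness nor $\pi_1$.

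*The 1-handles.* The set $Y_0[i,j]$ is simply connected. The set $Y_0[i,j]\setminus L$ is homotopy equivalent to a circle, represented by a meridian $\mu$. For each $l$, attach two orientable 1-handles $a_l,b_l$ in $Y_0[l,l]\setminus L$. Take base points along a ray from the origin that otherwise misses $L$ and the tubes. Then $\pi_1(Y_1[i,j]\setminus L)$ is free on $\mu$ and the $a_l,b_l$ with $l\in[i,j]$, compatibly with inclusions. Putting $L$ back kills $\mu$.

*The 2-handles.* Represent $\alpha_l,\beta_l,\tau_l$ by embedded circles in $Y_1[l,l]\setminus L$. Represent $\gamma_l,\delta_l$ by embedded circles in $Y_1[l,l+1]\setminus L$. By general position all these circles can be taken disjoint. Attach 2-handles along them, choosing framings so that a spin structure on $V_1$ extends over $V_2$.

There are maps $K[l,l+1]\to Y_2[l,l+1]\setminus L$ that send the generators to the loops of the same names. Each 2-cell is mapped to a parallel copy of the core of its handle, together with a homotopy missing all the attaching circles. It therefore meets its own belt sphere once transversely, and meets no other belt sphere of a 2-handle.

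*The 3-handles.* By Lemma 3.2, each of $x_l,y_l,\tau_l$ gives a map $S^2\to Y_2[l,l+1]\setminus L$. Its intersection numbers with the belt spheres of the 2-handles are the coefficients of that chain. Since $m\ge5$, general position makes these maps disjoint embeddings. Their normal bundles have rank $n\ge3$ and are spin, hence trivial. Attach 3-handles along them.

Write $V=V_3$ and $Y=Y_3$. The attaching spheres of the 3-handles have codimension $n\ge3$, and their belt spheres have codimension $3$. So this last stage changes no fundamental groups. Van Kampen's theorem now gives, compatibly with inclusions,
$$\pi_1(Y[i,j]\setminus L)\cong\pi_1K[i,j],\qquad \pi_1(Y[i,j])\cong\pi_1K[i,j]/\langle\!\langle\mu\rangle\!\rangle. \tag{2}$$

Since $2+2<m$, we can perturb the map of $P=K[0,0]$ off the attaching 2-spheres. This gives $p:P\to Y\setminus L$. Similarly, a meridian disk can be taken to miss all attaching spheres. Thus $p(\mu)$ bounds a singular disk in $Y$ meeting $L$ once transversely. Orient $L$ so that the intersection is positive.

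**Step 2: the end of $Y$.** The sets $Y[i,\infty]$ are open and connected. The complement of $Y[i,\infty]$ is compact, since it is a closed subset of the union of a closed ball in $Y_0$ and finitely many handles. Every compact subset of $Y$ misses $Y[i,\infty]$ for large $i$.

By (2) and Lemma 3.1, the inclusion $Y[i+1,\infty]\to Y[i,\infty]$ is trivial on $\pi_1$. Hence $Y$ is simply connected at infinity. Also $Y[0,\infty]=Y\setminus\{0\}$, so $\pi_1(Y)=\mathbb Z/2\oplus\mathbb Z/3$, generated by $a_0=p(a)$ and $b_0=p(b)$.

**Step 3: homology.** The handle chain complex of $(V,V_0)$ is $C_3\to C_2\to C_1$. Here $C_2\to C_1$ is the map of Lemma 3.3, and the basis of $C_3$ maps to the elements $x_j,y_j,\tau_j$. Its finitely supported cochains compute $H^*_c(V,V_0)$. This equals $H_c^*(V)$, because a closed half-space has $H_c^*=0$.

By Lemma 3.3, the complex is the direct sum of
$$\mathbb Z\alpha_0\xrightarrow{\,2\,}\mathbb Za_0,\qquad \mathbb Z\beta_0\xrightarrow{\,3\,}\mathbb Zb_0,$$
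and complexes of the form $\mathbb Z\xrightarrow{1}\mathbb Z$. The change of basis and its inverse preserve finitely supported cochains. Consequently:

* $\tilde H_*(V)$ is $\mathbb Z/2\oplus\mathbb Z/3$ in degree 1 and vanishes otherwise;
* $H_c^*(V)$ is concentrated in degree 2;
* $H_c^*(V,V_0)\to H^*(V,V_0)$ is an isomorphism.

Duality gives $H_i(V,Y)\cong H_c^{m+1-i}(V)$, which vanishes unless $i=m-1$. Since $m-1\ge4$, we obtain $H_2(Y)\cong H_2(V)=0$.

**Step 4: four more handles give Euclidean space.** Attach two 2-handles to $V$, with spin framings, along disjoint circles in $Y\setminus(L\cup p(P))$ representing $a_0$ and $b_0$. The map $p$ extends, in the new boundary minus $L$, over the complex obtained from $P$ by adding relators $\varepsilon=a_0$ and $\varepsilon'=b_0$.

For this presentation, $a_0$ and $b_0$ are central in $F/[F,R]$. Hence $\alpha_0=\varepsilon^2$ and $\beta_0=\varepsilon'^{\,3}$ there. By (H), the cycles $2\varepsilon-\alpha_0$ and $3\varepsilon'-\beta_0$ are spherical. As in Step 1, represent them by disjoint framed 2-spheres missing $L$, and attach two 3-handles. Call the result $V'$ and its boundary $Y'$.

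The handle complex of $(V',V)$ is $\operatorname{diag}(2,3):\mathbb Z^2\to\mathbb Z^2$, in degrees 3 and 2. The connecting map $H_2(V',V)\to H_1(V)$ is an isomorphism, so $V'$ is acyclic.

Only finitely many handles were added, so $H_c^*(V',V)=H^*(V',V)$. Step 3 and the five lemma give
$$H_c^*(V')=H_c^*(V',V_0)\cong H^*(V',V_0)=0 .$$
By duality $H_*(V',Y')=0$, so $Y'$ is acyclic. It is simply connected because $a_0$ and $b_0$ have been killed. Thus $Y'$ is contractible.

The four surgeries took place in a compact set disjoint from $L$. Hence $Y$ and $Y'$ have a common open subset $O\supset L$ whose complement in each of them is compact. By Step 2, $Y'$ is simply connected at infinity. So $Y'$ is diffeomorphic to $\mathbb R^m$.

**Step 5: compactification.** Let $W=Y\cup\{\infty\}$ be the one-point compactification, and put
$$\Sigma=L\cup\{\infty\},\qquad \Omega=O\cup\{\infty\}.$$
The set $\Omega$ is open both in $W$ and in $Y'\cup\{\infty\}=S^m$. Therefore $W$ is a closed topological manifold. It is orientable because $Y$ is. Since $L\cong\mathbb R^n$ is properly and smoothly embedded, $\Sigma$ is an $n$-sphere and property 3 holds.

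Removing a point of $W$ changes neither $H_1$ nor $H_2$. So property 1 follows from Steps 2 and 3.

The disk in property 2 was found in Step 1. By (2), there is a class in $H^1(Y\setminus L)$ with value $1$ on $\mu$ and value $0$ on all $a_j,b_j$. Its coboundary in $H^2(Y,Y\setminus L)$ is the Thom class of $L$, so the Thom class maps to zero in $H^2(Y)$. Under the duality $H^2(Y)\cong H_n(W,\infty)=H_n(W)$, the image of the Thom class corresponds to $[\Sigma]$. Hence $[\Sigma]=0$. ∎

## 5. Proofs of the theorems

**Proof of Theorem A.** Regard $\Omega$ as an open subset of both $W$ and $S^m$. Choose $z\in S^m\setminus\Sigma$, and identify $S^m\setminus\{z\}$ with $\mathbb R^m$ by stereographic projection. Let $f$ be the resulting embedding $S^n\cong\Sigma\to\mathbb R^m$, and let
$$U=\Omega\setminus\big(p(P)\cup\{z\}\big).$$

A tame embedding $S^n\to U$ homologous to $f$ in $U$ would also be a tame embedding into $W\setminus p(P)$, homologous there to $\Sigma$. Corollary 2.3 excludes this: take $Q=W$ and $k=1$, and use Proposition 4.1 and $H_1(S^n)=0$.

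Every map sufficiently close to $f$ is homotopic to $f$ within $U$ by a straight-line homotopy. This proves the last assertion. ∎

**Proof of Theorem B.** It suffices to show that every tame $e\in\operatorname{Emb}_0(M,N)$ is a limit of embeddings in $\operatorname{Emb}_0(M,N)$ that are not limits of tame embeddings. Indeed, any nonempty open subset of the closure of the tame embeddings would contain a tame embedding.

Let $u\in H^2(N)$ be dual to $e_*[M]$. It vanishes on the compact ANR $e(M)$, and hence on a neighborhood of $e(M)$. Inside this neighborhood choose a compact connected codimension zero submanifold $Q_0$ with $e(M)\subset\operatorname{int}Q_0$. Since $u|_{Q_0}=0$, duality gives $e_*[M]=0$ in $H_n(Q_0,\partial Q_0)$. Fix
$$k>3\big(d(H_2(Q_0))+d(H_1(M))\big).$$

The embedding $e$ is locally flat along the interior of any $n$-simplex of $e(M)$ in a polyhedral chart. So there are arbitrarily small disjoint balls $B_1,\dots,B_k\subset\operatorname{int}Q_0$ such that each $(B_i,B_i\cap e(M))$ is a standard ball pair. Also choose a small smooth standard ball pair $(B,B\cap\Sigma)$ in $O$, centered on $L$ and missing $p(P)$ and the disk of Proposition 4.1.

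Using these balls, and the same gluing maps in both cases, form the oriented connected sums of pairs
$$(Q,h(M))=(Q_0,e(M))\ \#\ k\,(W,\Sigma),$$
$$(Q_0,f(M))=(Q_0,e(M))\ \#\ k\,(S^m,\Sigma).$$
In the second sum, the $i$-th copy of the ball $S^m\setminus\operatorname{int}B$ is identified with $B_i$ by coning the gluing map. Thus $f$ agrees with $e$ outside the disks $e^{-1}(B_i)$, and maps each such disk into $B_i$. It is homotopic to $e$, so it lies in $\operatorname{Emb}_0(M,N)$. It is as close to $e$ as we wish if the $B_i$ are small.

Since $\Omega$ is common to $W$ and $S^m$, there is a homeomorphism from a neighborhood of $f(M)$ in $N$ to a neighborhood of $h(M)$ in $Q$ carrying $f$ to $h$. If $f$ were a limit of tame embeddings, then $h$ would be one too.

The $k$ copies of $p$ give maps $p_i:P\to\operatorname{int}Q\setminus h(M)$, with the required meridian disks. By Proposition 4.1,
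$$H_1(Q)=H_1(Q_0)\oplus(\mathbb Z/2\oplus\mathbb Z/3)^k,\qquad H_2(Q)=H_2(Q_0),$$
and the new summands of $H_1(Q)$ are generated by the $p_i(a)$ and $p_i(b)$. Moreover, every component of $h_*[M]$ in
$$H_n(Q,\partial Q)=H_n(Q_0,\partial Q_0)\oplus H_n(W)^k$$
is zero. So Corollary 2.3 applies.

Every map sufficiently close to $h$ is homotopic to $h$ in $\operatorname{int}Q\setminus\bigcup_i p_i(P)$, and is therefore not a tame embedding. Hence $f$ is not a limit of tame embeddings. ∎

**Remarks.**

1. The wild complement escapes Proposition 2.1 because its group is infinitely generated. By (2), it maps onto $(\mathbb Z[1/33]\oplus\mathbb Z[1/2])\rtimes\mathbb Z$, where $\mu$ acts by $(3,4)$, via $a_j\mapsto((2/11)^j,0)$ and $b_j\mapsto(0,3^j)$.
2. Although the embedding in Theorem A is wild at only one point, the obstruction is global. By Venema's theorem [V2], its restriction to every $n$-cell in $S^n$ can be approximated by locally flat embeddings.
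3. The hypothesis $n\ge3$ is used in Section 4. The argument does not decide whether every wild 2-sphere in $\mathbb R^4$ has topologically locally flat approximations.
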